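\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Qcm}{\mathbb{Q}^{\mathrm{cm}}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\title{On CM abelian varieties over totally real and CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that only finitely many CM abelian varieties of dimension at most five can be defined over a totally real or CM field, with no restriction on its degree. The case of elliptic curves is Chowla's theorem on discriminants with one class per genus. In every dimension we prove finiteness for several large classes of endomorphism fields, including Weyl CM fields, and show that the endomorphism field is always almost unramified over its real subfield.
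\end{abstract}

\section{Introduction}

Tsimerman's lower bound for Galois orbits of special points \cite{Ts18} was used by Orr and Skorobogatov \cite{OS} to show that, up to isomorphism over $\Qbar$, finitely many CM abelian varieties of a given dimension are defined over number fields of bounded degree. Kawaguchi and Pazuki \cite{KP} have since constructed infinite extensions of $\Q$ containing finitely many moduli of simple principally polarized CM abelian varieties of each dimension. One would like to have finiteness over infinite extensions that occur naturally, such as the field $\Q^{\mathrm{tr}}$ of totally real numbers, or the union $\Qcm=\Q^{\mathrm{tr}}(i)$ of all CM fields. We formulate this as follows.

\begin{conjecture}\label{conj}
Let $\mathcal{A}(n,g)$ be the set of $\Qbar$-isomorphism classes of $g$-dimensional CM abelian varieties that have a model over a number field $K$ with $[K\Qcm:\Qcm]\leq n$. Then $\mathcal{A}(n,g)$ is finite for all $n$ and $g$.
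\end{conjecture}

Here $A$ is a \textbf{CM abelian variety} if $\End_{\Qbar}(A)\otimes\Q$ contains a commutative semisimple algebra of dimension $2\dim A$. The word ``simple'' always means geometrically simple.

A singular modulus lies in $\Qcm$ exactly when the class group of its order is killed by $2$ (see for instance \cite[\S2]{Sa}). The first case of the conjecture is therefore a classical result, which contains the finiteness of Euler's idoneal numbers:

\begin{theorem}[Chowla \cite{Ch}]\label{thm_Chowla}
The set $\mathcal{A}(1,1)$ is finite.
\end{theorem}

In higher degree, the closest results we know concern exponents of class groups. Earnest and K\"orner \cite{EK} treat CM fields with a fixed real subfield and a given $2$-power exponent. Louboutin and Okazaki \cite{LoOk} and Amoroso and Dvornicich \cite{AD} let the real subfield vary, assuming the Generalized Riemann Hypothesis. Two difficulties are absent from theorem \ref{thm_Chowla}: genus theory does not control the $2$-torsion in the class group of a varying real subfield, and the Galois action only sees the image of the reflex norm.

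Our results are unconditional. We write $\Delta_k$ for the absolute value of the discriminant of a number field $k$. If $E$ is a CM field with maximal real subfield $F$, then $\Delta_E\geq\Delta_F^2$, with equality exactly when $E/F$ is unramified at all finite places. We first show that for the fields of conjecture \ref{conj} this is nearly an equality:

\begin{theorem}\label{thm_ram}
Let $A\in\mathcal{A}(n,g)$ be simple, let $E=\End_{\Qbar}(A)\otimes\Q$, and let $F$ be the maximal real subfield of $E$. For every $\eps>0$ we have $\Delta_E\leq C(n,g,\eps)\,\Delta_F^{2+\eps}$.
\end{theorem}

Combining this with estimates for class groups we obtain our main result:

\begin{theorem}\label{thm_main}
Fix $n$, $g$ and $\eta>0$. Let $E$ be a CM field of degree $2m$ with real subfield $F$, and let $L$ and $\widetilde F$ be the Galois closures of $E$ and $F$. Call $E$ admissible if at least one of the following holds:
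\begin{enumerate}
\item[(a)] $m\leq5$;
\item[(b)] $\Delta_E\geq\Delta_F^{2+\eta}$;
\item[(c)] $[L:\Q]$ is a power of $2$;
\item[(d)] $[L:\widetilde F]\geq2^{m-1}$;
\item[(e)] $m$ is odd and $\Gal(\widetilde F/\Q)$ contains the alternating group $A_m$.
\end{enumerate}
There are only finitely many $A\in\mathcal{A}(n,g)$ all of whose simple factors have an admissible endomorphism field. In particular, conjecture \ref{conj} holds for $g\leq5$ and all $n$.
\end{theorem}

Nothing is assumed about polarizations or about the orders that act. Condition (d) covers the generic case of Weyl CM fields, for which $[L:\Q]=2^mm!$. We do not prove conjecture \ref{conj} in full for $g\geq6$. We do show that it follows from either the Generalized Riemann Hypothesis or the expected bound for $2$-torsion in class groups.

The article is organized as follows. Section \ref{sect_red} reduces the problem to bounding $\Delta_E$. In \S\ref{sect_reflex} we show that most conjugates of a simple member of $\mathcal{A}(n,g)$ differ from it by an ideal of $F$. In \S\ref{sect_GR} we deduce that a suitable isogenous variety has a short period at many complex places, and the period theorem of Gaudron and R\'emond then gives theorem \ref{thm_ram}. Theorem \ref{thm_main} is proved in \S\ref{sect_concl}, and \S\ref{sect_rem} discusses the cases left open.

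\section{Preliminary reductions}\label{sect_red}

We view $\Qbar$ inside $\mathbb{C}$ and denote complex conjugation by $c$ or by a bar. The extension $\Qcm/\Q$ is Galois, and $c$ is central in its Galois group. Implied constants depend only on $n$, $g$ and $\eps$ unless otherwise stated, and an estimate involving $\eps$ is asserted for all $\eps>0$. We write $\omega(d)$ for the number of primes dividing $d$, and often use that $C^{\omega(d)}\ll_{C} d^\eps$. For an abelian group $\Gamma$, the subgroup of squares is $\Gamma^2$.

We recall the main theorem of complex multiplication (\cite[Theorem 18.6]{Sh}, \cite[\S9]{Mi}). Let $B/\Qbar$ be a CM abelian variety, with $B(\mathbb{C})=V/\Lambda$. Let $Z$ be the centre of $\End(B)\otimes\Q$ and let $L$ be a Galois CM field splitting $Z$. The reflex norm is a homomorphism of tori $N:L^\times\to Z^\times$ satisfying
\begin{equation}\label{eq_norm}
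N(\bar s)=\overline{N(s)},\qquad N(s)N(\bar s)=N_{L/\Q}(s).
\end{equation}
If $\sigma\in\Gal(\Qbar/L)$ acts on $L^{\mathrm{ab}}$ as the Artin symbol of a finite id\`ele $s$, then
\begin{equation}\label{eq_CM}
B^\sigma(\mathbb{C})\cong V/N(s)^{-1}\Lambda,
\end{equation}
compatibly with the action of $Z$. Under this isomorphism the Riemann form of a polarization is multiplied by a positive rational number.

The hypothesis on the field of definition enters through the next lemma.

\begin{lemma}\label{lem_sq}
Let $L$ be a CM field and $H/L$ a finite abelian extension with group $\Gamma$, such that $[H\Qcm:\Qcm]\leq n$. If $s\bar s$ has trivial Artin symbol in $\Gamma$ for every id\`ele $s$, then $|\Gamma^2|\leq n$.
\end{lemma}
\begin{proof}
The field $H_0=H\cap\Qcm$ contains $L$, and $[H:H_0]\leq n$. Since $c$ is central in $\Gal(\Qcm/\Q)$, it preserves $H_0$, and the Artin symbols of $s$ and $\bar s$ agree on $H_0$. Hence $s^2$ acts trivially on $H_0$, that is, $\Gamma^2\subseteq\Gal(H/H_0)$.
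\end{proof}

We shall use three results of Tsimerman. They rest on the averaged Colmez formula \cite{AGHM,YZ}.

\begin{theorem}[{\cite[\S\S3--5]{Ts18}}]\label{thm_Ts}
For every $g$ there is $\kappa_g>0$ such that the following hold for CM abelian varieties $B/\Qbar$ of dimension $g$.
\begin{enumerate}
\item If $B$ is simple and $\End(B)=\mathcal{O}_E$, its stable Faltings height is at most $C(g,\eps)\Delta_E^\eps$.
\item Under the same hypothesis, the field of moduli of $B$ has degree $\gg\Delta_E^{\kappa_g}$.
\item If $\lambda$ is a principal polarization of $B$ and $R$ is the centre of $\End(B)$, the field of moduli of $(B,\lambda)$ has degree $\gg|\disc R|^{\kappa_g}$.
\end{enumerate}
\end{theorem}

It is enough to control the endomorphism fields:

\begin{lemma}\label{lem_orders}
Let $\mathcal{E}$ be a finite set of CM fields. There are only finitely many $A\in\mathcal{A}(n,g)$ all of whose simple factors have their endomorphism field in $\mathcal{E}$.
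\end{lemma}
\begin{proof}
In this proof constants may depend on $\mathcal{E}$. Let $A$ be defined over $K$, with $[K\Qcm:\Qcm]\leq n$. By Zarhin's trick, $B=(A\times A^\vee)^4$ has a principal polarization $\lambda$ over $K$. The centre $R$ of $\End_{\Qbar}(B)$ is an order in a product $Z$ of at most $g$ fields from $\mathcal{E}$. Fix a Galois CM field $L$ containing all the fields in $\mathcal{E}$, and let $k\subseteq K$ be the field of moduli of $(B,\lambda)$.

By \eqref{eq_CM} the extension $kL/L$ is abelian, say with group $\Gamma$. An id\`ele $s$ has trivial symbol in $\Gamma$ whenever $N(s)\in\Q^\times\widehat R^\times$. Indeed, in that case $N(s)^{-1}\Lambda=a\Lambda$ with $a\in\Q^\times$, and multiplication by $a$ respects the two polarizations because they are proportional and both principal. This applies to $s\bar s$ by \eqref{eq_norm}, so $|\Gamma^2|\leq n$ by lemma \ref{lem_sq}. It also applies to local units at primes not dividing $\disc R$, so $kL/L$ is unramified at these primes. Kummer theory now gives
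\[
[k:\Q]\leq n\,[L:\Q]\,|\Gamma/\Gamma^2|\ll 2^{[L:\Q]\,\omega(\disc R)}\ll|\disc R|^\eps .
\]
By theorem \ref{thm_Ts}(3), $|\disc R|$ is bounded, so there are finitely many possibilities for $R$.

Since $R$ is central, it acts on the factor $A$ of $B$. By the Jordan--Zassenhaus theorem there are finitely many possibilities for the $R$-module $H_1(A(\mathbb{C}),\Z)$. As $A$ has CM, its complex structure is given by one of the finitely many square roots of $-1$ in $Z\otimes\mathbb{R}$. The lemma follows.
\end{proof}

Let $\mathcal{T}(n,g)$ be the set of CM types $(E,\Phi)$ of the simple $g$-dimensional CM abelian varieties which are defined, together with all their endomorphisms, over a number field $K$ with $[K\Qcm:\Qcm]\leq n$.

\begin{lemma}\label{lem_simple}
There is a constant $b(g)$ such that, for $A\in\mathcal{A}(n,g)$, every simple factor of $A$ has its type in $\mathcal{T}(b(g)n,g')$ for some $g'\leq g$.
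\end{lemma}
\begin{proof}
By \cite{Si}, all endomorphisms of $A$ are defined over an extension of its field of definition of degree at most some $b(g)$. The abelian subvarieties of $A$, and their endomorphisms, are then defined over the same extension.
\end{proof}

\section{The image of the reflex norm}\label{sect_reflex}

From now on $(E,\Phi)$ is an element of $\mathcal{T}(n,g)$, and $F$, $L$, $\widetilde F$ are as in theorem \ref{thm_main}. We put
\[
G=\Gal(L/\Q),\qquad \Sigma=\operatorname{Hom}(E,L),\qquad \CC=\Cl(L),\qquad D=\Delta_E/\Delta_F^2 .
\]
Note that $|G|\leq2^gg!$ and $\Delta_L\leq\Delta_E^{O(1)}$. The type $\Phi$ is primitive, which means that its conjugates under $G$ separate the elements of $\Sigma$ \cite[\S8.2]{Sh}. Consider the homomorphism
\[
\nu:\Z[\Sigma]\otimes\CC\longrightarrow\Cl(E),\qquad \tau\otimes[\mathfrak{a}]\longmapsto\big[\tau^{-1}N_{L/\tau E}(\mathfrak{a})\big].
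\]
It is invariant under the diagonal action of $G$. We identify a CM type with the sum of its elements. The reflex norm then acts on ideal classes by $x\mapsto\nu(\Phi\otimes x)$, see \cite[\S1]{Mi}. We denote its image by $M\subseteq\Cl(E)$, and we let $J\subseteq\Cl(E)$ be the image of $\Cl(F)$.

We need two standard facts from genus theory.

\begin{lemma}\label{lem_genus}
\begin{enumerate}
\item The group $J$ has index $\ll\Delta_E^\eps$ in the group $\Cl(E)^c$ of classes fixed by $c$.
\item For a subfield $k\subseteq L$ with $\Gamma=\Gal(L/k)$, the norm map $\CC_\Gamma\to\Cl(k)$ on coinvariants has kernel of order $\ll\Delta_E^\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $\bar{\mathfrak{a}}=\gamma\mathfrak{a}$, the class of $\gamma\bar\gamma$ in $\mathcal{O}_F^\times/N_{E/F}\mathcal{O}_E^\times$ depends only on $[\mathfrak{a}]$. This defines a homomorphism from $\Cl(E)^c$ to a group of order at most $2^g$. By Hilbert's theorem 90, the classes in its kernel are represented by $c$-invariant ideals. Among these, the ideals coming from $F$ have index $2^t$, where $t\leq g\,\omega(\Delta_E)$ is the number of finite primes of $F$ ramified in $E$.

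(2) Let $C_L$ be the id\`ele class group of $L$, and let $U_L$ and $U_k$ be the groups of id\`eles of $L$ and $k$ that are units at all finite places. The kernel is represented by the elements of $C_L$ whose norm lies in the image of $U_k$. We have $[U_k:N_{L/k}U_L]\leq|\Gamma|^r\ll\Delta_E^\eps$, where $r$ counts the places of $k$ ramified in $L$. Hence a subgroup of index $\ll\Delta_E^\eps$ of the kernel is represented by id\`ele classes of norm $1$. This subgroup is a quotient of $\widehat H^{-1}(\Gamma,C_L)\cong\widehat H^{-3}(\Gamma,\Z)$, whose order is bounded in terms of $|\Gamma|$.
\end{proof}

The following proposition says that $M$ essentially comes from $F$.

\begin{proposition}\label{prop_upper}
We have $|M^2|\leq n$ and $[M:M\cap J]\ll\Delta_E^\eps$. Moreover $|M|\ll\Delta_E^\eps\,|\Cl(F)[2]|$.
\end{proposition}
\begin{proof}
Let $A/K$ have type $(E,\Phi)$, as in the definition of $\mathcal{T}(n,g)$, and view its period lattice $\Lambda$ inside $E$. Let $H/L$ be the unramified abelian extension corresponding to the quotient $M$ of $\CC$. If $\sigma$ fixes $KL$ and corresponds to the id\`ele $s$, then by \eqref{eq_CM} the lattices $\Lambda$ and $N(s)^{-1}\Lambda$ differ by an element of $E^\times$. So do the fractional ideals they generate, hence $N(s)$ has trivial class. This shows that $H\subseteq KL$. By \eqref{eq_norm} we may apply lemma \ref{lem_sq}, and we get $|M^2|\leq n$.

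Thus $M[2]$ has index at most $n$ in $M$. Again by \eqref{eq_norm}, $c$ acts on $M$ by inversion, so $M[2]=M\cap\Cl(E)^c$. The second claim now follows from lemma \ref{lem_genus}(1). Finally $M\cap J$ is contained in $J[2]$, and $|J[2]|\leq|\Cl(F)[2]|$ because $J$ is a quotient of $\Cl(F)$.
\end{proof}

For a lower bound we compare lattices of cocharacters, as in \cite{Ts12,UY}. Let $Y\subseteq\Z[\Sigma]$ be the span of all CM types of $E$, and let $X\subseteq Y$ be the span of the conjugates of $\Phi$.

\begin{proposition}\label{prop_lower}
Suppose that $Y/X$ is cyclic and that $\Gamma=\Gal(L/k)$ acts trivially on it, for some subfield $k\subseteq L$. Then
\[
|M|\gg\Delta_E^{-\eps}\left(\frac{\Delta_E}{\Delta_F\Delta_k}\right)^{1/2}.
\]
\end{proposition}
\begin{proof}
By $G$-invariance we have $M=\nu(X\otimes\CC)$. Put $M'=\nu(Y\otimes\CC)$. The group $M'/M$ is a quotient of $((Y/X)\otimes\CC)_\Gamma$, hence of $\CC_\Gamma$. Lemma \ref{lem_genus}(2) gives
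\[
[M':M]\ll\Delta_E^\eps\,|\Cl(k)|\ll\Delta_E^{2\eps}\Delta_k^{1/2}.
\]
Now fix $\tau\in\Sigma$. Since $\tau-\bar\tau\in Y$, the group $M'$ contains $x/\bar x$ for every $x\in\nu(\tau\otimes\CC)$. By class field theory, $\nu(\tau\otimes\CC)$ has index at most $[L:\tau E]$ in $\Cl(E)$. Therefore
\[
|M'|\gg\frac{|\Cl(E)|}{|\Cl(E)^c|}\gg\Delta_E^{-\eps}\,\frac{|\Cl(E)|}{|\Cl(F)|}\gg\Delta_E^{-2\eps}\left(\frac{\Delta_E}{\Delta_F}\right)^{1/2}.
\]
The last step is the Brauer--Siegel theorem in bounded degree, together with the fact that the regulator of $E$ is at most $2^{g-1}$ times that of $F$.
\end{proof}

\section{A theorem of Gaudron and R\'emond}\label{sect_GR}

An ample line bundle $\mathcal{L}$ on a complex abelian variety $V/\Lambda$ of dimension $g$ determines a Hermitian norm on $V$, through its Riemann form. The covolume of $\Lambda$ for this norm is $h^0(\mathcal{L})$. We write $\rho(V/\Lambda,\mathcal{L})$ for the least norm of a nonzero element of $\Lambda$. For simple varieties this is the essential minimum of \cite{GR}, and the period theorem takes the following form.

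\begin{theorem}[{\cite[Th\'eor\`eme 1.2]{GR}}]\label{thm_GR}
Let $B$ be a simple abelian variety of dimension $g$ over a number field $k$, and let $\mathcal{L}$ be an ample line bundle on $B$. Then
\[
\frac{1}{[k:\Q]}\sum_{\sigma:k\to\mathbb{C}}\frac{h^0(\mathcal{L})^{1/g}}{\rho(B_\sigma,\mathcal{L}_\sigma)^2}\leq C(g)\max\left\{1,\,h_{\mathrm{Fal}}(B),\,\log h^0(\mathcal{L})\right\}.
\]
\end{theorem}

A lattice that comes from $F$ has a short period, whatever the polarization:

\begin{lemma}\label{lem_short}
Let $\mathfrak{b}$ be a fractional ideal of $F$, and let $\mathcal{L}$ be an ample line bundle on $B=\mathbb{C}^g/\Phi(\mathfrak{b}\mathcal{O}_E)$. Then $\rho(B,\mathcal{L})^2\leq2g\,h^0(\mathcal{L})^{1/g}D^{-1/(2g)}$.
\end{lemma}
\begin{proof}
As $B$ is simple, the Rosati involution of $\mathcal{L}$ is complex conjugation on $E$. The eigenlines of $E$ in $\mathbb{C}^g$ are therefore orthogonal, so $\|z\|^2=\sum_{\varphi\in\Phi}a_\varphi|z_\varphi|^2$ with $a_\varphi>0$. Setting $a=\prod a_\varphi$, we have
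\[
h^0(\mathcal{L})=2^{-g}a\,(\mathrm{N}\mathfrak{b})^2\Delta_E^{1/2},
\]
where $\mathrm{N}\mathfrak{b}$ is the absolute norm of the ideal $\mathfrak{b}$ of $F$. The sublattice $\Phi(\mathfrak{b})$ spans $\mathbb{R}^g$, and its covolume $v$ there satisfies
\[
v^2=a\,(\mathrm{N}\mathfrak{b})^2\Delta_F=2^gh^0(\mathcal{L})D^{-1/2}.
\]
By Minkowski's theorem it contains a nonzero vector of squared norm at most $g\,v^{2/g}$.
\end{proof}

\begin{proposition}\label{prop_ram}
For $(E,\Phi)\in\mathcal{T}(n,g)$ we have $D\ll\Delta_E^\eps$.
\end{proposition}
\begin{proof}
We apply theorem \ref{thm_GR} to $B=\mathbb{C}^g/\Phi(\mathcal{O}_E)$, and first choose a polarization. The successive minima of $\Phi(\mathcal{O}_E)$ for the standard norm are at least $1$, and their product is $\ll\Delta_E^{1/2}$. Its covering radius is therefore $\ll\Delta_E^{1/2}$. So there is $x\in\mathcal{O}_E$ with $0<\operatorname{Im}\varphi(x)\ll\Delta_E^{1/2}$ for all $\varphi\in\Phi$. With $\xi=x-\bar x$, the form $\operatorname{Tr}_{E/\Q}(\xi\bar yz)$ defines an ample line bundle $\mathcal{L}$ such that
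\[
h^0(\mathcal{L})=\big(N_{E/\Q}(\xi)\,\Delta_E\big)^{1/2}\ll\Delta_E^{(g+1)/2}.
\]

Let $k$ be a Galois number field which contains the Hilbert class field of $L$ and over which $B$, its endomorphisms and $\mathcal{L}$ are defined. By \eqref{eq_CM}, sending $\sigma$ to the ideal class of the period lattice of $B_\sigma$ gives a surjective homomorphism $\Gal(k/L)\to M$. By proposition \ref{prop_upper}, the preimage of $M\cap J$ has index $\ll\Delta_E^\eps$ in $\Gal(k/\Q)$. Lemma \ref{lem_short} applies to $(B_\sigma,\mathcal{L}_\sigma)$ for every $\sigma$ in this preimage. We keep only these terms in theorem \ref{thm_GR} and bound the height by theorem \ref{thm_Ts}(1). This gives
\[
\Delta_E^{-\eps}D^{1/(2g)}\ll\max\left\{1,\,h_{\mathrm{Fal}}(B),\,\log h^0(\mathcal{L})\right\}\ll\Delta_E^\eps. \qedhere
\]
\end{proof}

Since $\Delta_E=D\Delta_F^2$, theorem \ref{thm_ram} follows from this proposition and lemma \ref{lem_simple}.

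To compare the two bounds of \S\ref{sect_reflex} we use a theorem of Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao \cite[Theorem 1.1]{BSTTTZ}. For every $m$ there is $\delta_m\in(0,1/2)$ such that all number fields $k$ of degree $m$ satisfy
\begin{equation}\label{eq_2tors}
|\Cl(k)[2]|\ll_m\Delta_k^{1/2-\delta_m}.
\end{equation}
For $m\leq2$ this is classical.

\begin{corollary}\label{cor_crit}
Suppose that the hypothesis of proposition \ref{prop_lower} holds for a field $k$ with $\Delta_k\leq8D$. Then $\Delta_E\ll1$.
\end{corollary}
\begin{proof}
We have $\Delta_E/(\Delta_F\Delta_k)\geq\Delta_F/8$. Propositions \ref{prop_upper} and \ref{prop_lower}, together with \eqref{eq_2tors}, give $\Delta_F^{1/2}\ll\Delta_E^\eps\Delta_F^{1/2-\delta_g}$. Hence $\Delta_F\ll\Delta_E^\eps$. By proposition \ref{prop_ram} we get $\Delta_E=D\Delta_F^2\ll\Delta_E^{3\eps}$, and it suffices to take $\eps<1/3$.
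\end{proof}

\section{Conclusion}\label{sect_concl}

By lemmas \ref{lem_orders} and \ref{lem_simple} and Hermite's theorem, theorem \ref{thm_main} is a consequence of the following statement.

\begin{theorem}
If $(E,\Phi)\in\mathcal{T}(n,g)$ and $E$ is admissible, then $\Delta_E$ is bounded in terms of $n$, $g$ and $\eta$.
\end{theorem}
\begin{proof}
The action on $\Sigma$ embeds $G$ in $\mathbb{F}_2^g\rtimes S_g$. Its image $G_0=\Gal(\widetilde F/\Q)$ in $S_g$ is transitive. The kernel $P=\Gal(L/\widetilde F)$ is a $G_0$-submodule of $\mathbb{F}_2^g$ containing $c=(1,\dots,1)$.

Given any CM type $\Psi=\{\psi_1,\dots,\psi_g\}$, we can use it as an origin, as follows. Put $e_i=\bar\psi_i-\psi_i$, and $e_S=\sum_{i\in S}e_i$ for $S\subseteq\{1,\dots,g\}$. The CM types of $E$ are then the elements $\Psi+e_S$, and $\Psi,e_1,\dots,e_g$ is a basis of $Y$. We let $I$ be the span of the differences $e_i-e_j$, and record an observation:
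\begin{itemize}
\item[$(*)$] If $I\subseteq X$, then $Y/X$ is cyclic and the stabilizer of $\Psi$ in $G$ acts trivially on it.
\end{itemize}
Indeed, $Y$ is spanned by $\Phi$, $e_1$ and $I$. An element $\gamma$ fixing $\Psi$ permutes the $e_i$, so $(\gamma-1)Y\subseteq I$.

\medskip\noindent\emph{Case (b).} This is immediate from proposition \ref{prop_ram}.

\medskip\noindent\emph{Case (c), which includes $g\leq2$.} We use the standard bound for $2$-torsion in $2$-extensions (compare \cite{KW}). The ring $\mathbb{F}_2[G]$ is local, so Nakayama's lemma gives $|\CC/\CC^2|\leq|\CC_G|^{|G|}$. This is $\ll\Delta_E^\eps$ by lemma \ref{lem_genus}(2). Hence $|M|\leq n\,|M/M^2|\ll\Delta_E^\eps$. By \eqref{eq_CM}, the field of moduli of $\mathbb{C}^g/\Phi(\mathcal{O}_E)$ has degree at most $|G|\,|M|$. We conclude by theorem \ref{thm_Ts}(2).

\medskip\noindent\emph{Case (d), with $g\geq3$.} The only nonzero $G_0$-invariant linear form on $\mathbb{F}_2^g$ is the sum of the coordinates. So $P$ contains the submodule $W$ of vectors of even weight. Taking $\Psi=\Phi$, we see that $X$ contains $e_i+e_j$ for all $i\neq j$. As $g\geq3$, this forces $|Y/X|\leq2$, and corollary \ref{cor_crit} applies with $k=\Q$.

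\medskip\noindent\emph{Case (e) with $g\geq3$, and all fields with $g=3$ or $g=5$.} Since $g$ is odd, $\mathbb{F}_2^g=\langle c\rangle\oplus W$. The $G_0$-module $W$ is irreducible. This is well known if $G_0\supseteq A_g$. For $g=3,5$ it is already irreducible under a $g$-cycle, because $2$ is a primitive root modulo $g$. So either $P=\mathbb{F}_2^g$, and we are in case (d), or $P=\langle c\rangle$, which we now assume.

The sum of the coordinates defines a homomorphism $G\to\mathbb{F}_2$ which is nonzero on $c$. Hence $G\cong\langle c\rangle\times G_0$. The subgroup fixing $E$ is the graph of a homomorphism $G_1\to\langle c\rangle$, where $G_1\subset G_0$ is a point stabilizer. The group $G_0$ is $A_g$ or $S_g$, or else $g=5$ and $G_0=\mathbb{F}_5\rtimes G_1$. In each case the homomorphism extends to $G_0$. The graph of the extension fixes an imaginary quadratic field $k$, and $E=Fk$.

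Let $\Psi$ be a CM type induced from $k$. Its stabilizer is $\Gal(L/k)$, which permutes the $e_i$ through $G_0$. As $\Phi$ is primitive, we have $\Phi=\Psi+e_S$ with $0<|S|<g$. The lattice $X$ contains the elements $e_{\gamma S}-e_S$ for $\gamma\in G_0$, and we claim that they span $I$.
\begin{itemize}
\item If $G_0\supseteq A_g$, this holds because $G_0$ is transitive on subsets of size $|S|$.
\item If $g=3$ or $5$, a $g$-cycle makes $I$ into a free module of rank one over $\Z[\zeta]$, where $\zeta$ is a primitive $g$-th root of unity. Numbering the $e_i$ along the cycle, we find that $X$ contains $uI$, where $u=\sum_{i\in S}\zeta^i$. Up to sign, $u$ is a sum of one or two distinct $g$-th roots of unity, so it is a unit.
\end{itemize}
By $(*)$, the hypothesis of proposition \ref{prop_lower} holds for $k$.

It remains to bound $\Delta_k$. Let $p$ be an odd prime dividing $\Delta_k$. As $g$ is odd, some prime of $F$ above $p$ has odd ramification index, and this prime ramifies in $Fk$. Hence $p$ divides $D$. It follows that $\Delta_k\leq8D$, and corollary \ref{cor_crit} applies.

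\medskip\noindent\emph{The case $g=4$.} By case (c) we may assume that $3$ divides $|G|$, so that $G_0\supseteq A_4$. The sixteen CM types form eight complex conjugate pairs. These fall into two classes of four pairs, according to the parity of $|S|$, and this partition does not depend on the origin. Let $G^+$ be the subgroup of $G$ preserving each class. It has index at most $2$, it contains $c$, and its image in $S_4$ contains $A_4$.

An element of order $3$ of $G^+$ fixes one of the sixteen types. With that type as origin, it acts by a $3$-cycle on the $e_i$, and hence by a $3$-cycle on each class of four pairs. The $G^+$-orbit of $\{\Phi,\bar\Phi\}$ thus has size $1$, $3$ or $4$.

Since $\Phi$ is primitive, $G$ acts faithfully on $G\Phi$. If the orbit had size $1$, then $G\Phi$ would consist of at most two pairs and $G$ would be a $2$-group, which is excluded. If it has size $4$, then with $\Psi=\Phi$ the lattice $X$ contains all the $e_i+e_j$, and we conclude as in case (d).

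Suppose finally that it has size $3$. Then $G^+$ fixes the fourth pair $\{\Psi,\bar\Psi\}$ of the class, and we take $\Psi$ as origin. If $G\neq G^+$, the normal subgroup $G^+$ also fixes a pair in the other class. Such a pair contains $\Psi+e_i$ for a unique $i$, and $G^+$ must fix this index, contrary to transitivity. Hence $G=G^+$. The stabilizer of $\Psi$ is then $\Gal(L/k)$ for an imaginary quadratic field $k$, and
\[
G\Phi=\{\Psi+e_S : |S|=2\}.
\]
In particular $I\subseteq X$, so $(*)$ and proposition \ref{prop_lower} give
\begin{equation}\label{eq_low4}
|M|\gg\Delta_E^{-\eps}f^{1/2},\qquad\text{where } f=\frac{\Delta_E}{\Delta_F\Delta_k}.
\end{equation}

The reflex field $E^*$, fixed by the stabilizer of $\Phi$, is a sextic CM field with Galois closure $L$. Let $F^*$ be its cubic subfield. The subspace of $\Q[\Sigma]$ on which $c=-1$ is the direct sum of $I\otimes\Q$ and a line affording the quadratic character of $k$. The corresponding subspace of the permutation representation $\Q[G\Phi]$ has dimension $3$. It maps isomorphically onto $I\otimes\Q$, because the vectors $e_S-e_{S'}$, with $|S|=2$ and $S'$ the complement of $S$, span $I\otimes\Q$. Taking Artin conductors we obtain $f=\Delta_{E^*}/\Delta_{F^*}$. Consequently $\Delta_{F^*}\leq f$ and $\Delta_{E^*}\leq f^2$.

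The surjection $\CC\to M/M^2$ is invariant under the stabilizer of $\Phi$ and under $c$, hence under $\Gal(L/F^*)$. Proposition \ref{prop_upper}, lemma \ref{lem_genus}(2) and \eqref{eq_2tors} therefore give
\[
|M|\leq n\,|M/M^2|\ll\Delta_E^\eps\,|\Cl(F^*)[2]|\ll\Delta_E^\eps f^{1/2-\delta_3}.
\]
Comparing with \eqref{eq_low4} we find $f\ll\Delta_E^\eps$. On the other hand $\Delta_E\leq\Delta_L\leq\Delta_{E^*}^{O(1)}\leq f^{O(1)}$, so $\Delta_E\ll1$.

All fields with $g\leq5$ have now been treated, which settles case (a).
\end{proof}

\section{Some remarks on the remaining cases}\label{sect_rem}

Our two arguments have complementary limitations. Lemma \ref{lem_short} gives nothing when $E/F$ is unramified. The proof of proposition \ref{prop_lower} loses the order of $((Y/X)\otimes\CC)_G$, which for a general CM type we cannot bound well enough to use the small saving in \eqref{eq_2tors}. Our bounds are also ineffective as they stand, since they depend on the Brauer--Siegel theorem.

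We can nevertheless show that an infinite family of counterexamples would contradict two standard conjectures at once. The proof of the second assertion below is the usual argument for exponents of class groups, as in \cite{AD,LoOk}.

\begin{proposition}\label{prop_rem}
There is $\beta=\beta(n,g)>0$ such that every $(E,\Phi)\in\mathcal{T}(n,g)$ has the following properties:
\begin{enumerate}
\item $|\Cl(F)[2]|\gg\Delta_E^\beta$;
\item every prime $p$ that splits completely in $L$ satisfies $p\gg\Delta_E^\beta$.
\end{enumerate}
\end{proposition}
\begin{proof}
As in case (c) above, theorem \ref{thm_Ts}(2) gives $|M|\gg\Delta_E^{\kappa_g}$. So (1) follows from proposition \ref{prop_upper}.

For (2), let $\mathfrak{P}$ be a prime of $L$ above $p$. The group $M$ is killed by $r=2\cdot n!$, so $N(\mathfrak{P})^r=(\gamma)$ for some $\gamma\in E$. Put $u=\gamma/\bar\gamma$. For $\tau\in\Sigma$, the $\mathfrak{P}$-adic valuation of $\tau(u)$ is $r$ if $\tau\in\Phi$ and $-r$ otherwise. Thus if $\tau(u)=\tau'(u)$, no conjugate of $\Phi$ separates $\tau$ from $\tau'$, and $\tau=\tau'$. It follows that $p^ru$ generates $E$. It is an algebraic integer all of whose conjugates have modulus $p^r$, so $\Delta_E\leq(2p^r)^{2g(2g-1)}$.
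\end{proof}

\begin{corollary}
Conjecture \ref{conj} follows from either of the following hypotheses:
\begin{enumerate}
\item totally real fields $F$ of any fixed degree satisfy $|\Cl(F)[2]|\ll\Delta_F^\eps$;
\item the Generalized Riemann Hypothesis holds for Dedekind zeta functions of CM fields.
\end{enumerate}
\end{corollary}
\begin{proof}
Under the second hypothesis, some prime $p\ll(\log\Delta_L)^2$ splits completely in $L$ by \cite{LaOd}. In both cases proposition \ref{prop_rem} bounds $\Delta_E$ on $\mathcal{T}(n,g)$, and we conclude by lemmas \ref{lem_orders} and \ref{lem_simple}.
\end{proof}

\end{document}
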